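\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\sZ}{{}^{*}\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\nil}[1]{\|#1\|_{\mathrm{nil}}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\title{Rado's Theorem for Systems with Monomial Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
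\maketitle

\section*{Introduction}

A system of equations is \emph{partition regular} if every finite colouring of $\N=\{1,2,\dots\}$ admits a monochromatic solution. It is \emph{injectively} partition regular if this solution can be taken with distinct entries. Rado \cite{Ra} proved that a rational linear system $Ax=0$ is partition regular exactly when $A$ satisfies the \emph{columns condition}: its columns can be split into an ordered list of nonempty blocks so that the sum of each block lies in the span of the columns of the earlier blocks. In particular the first block sums to zero. The condition makes sense over any field.

Luperi Baglini \cite[Theorem 3.5.13]{LB12} showed that if $k\geq3$ and $\sum_{j=1}^k a_jx_j=0$ is injectively partition regular, then so is
\[
\sum_{j=1}^k a_jx_j\prod_{i\in F_j}y_i=0
\]
for all sets $F_1,\dots,F_k\subseteq\{1,\dots,n\}$. This contains the theorem of Bergelson \cite{Be} and Hindman \cite{Hi} on $x+y=zw$. Further sufficient conditions, allowing higher exponents, were given in \cite{LB14,DL}, and necessary conditions in \cite{DL,BLM}. The work closest to ours is that of Farhangi and Magner \cite{FM}. They proved that $ax+by=cwz^n$ is partition regular when one of $a/c$, $b/c$, $(a+b)/c$ is the $n$-th power of a nonnegative rational. They also found $p$-adic obstructions, and conjectured a criterion in terms of rational $n$-th powers for systems of such equations.

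We give a necessary and sufficient condition in the generality of Rado's theorem: there may be any number of equations, and the coefficients and exponents are arbitrary. Let $c_1,\dots,c_k\in\Q^m$ be column vectors, and let $\mathbf y^{\alpha_1},\dots,\mathbf y^{\alpha_k}$ be monomials in $\mathbf y=(y_1,\dots,y_n)$, of total degrees $d_1,\dots,d_k\geq0$. Consider the system
\begin{equation}\label{sys}
\sum_{j=1}^k c_j\,x_j\,\mathbf y^{\alpha_j}=0
\end{equation}
in the unknowns $x_1,\dots,x_k,y_1,\dots,y_n$. Put
\[
A(t)=\big(t^{d_1}c_1\mid\dots\mid t^{d_k}c_k\big),\qquad V=\Big\{z\in\Q^k:\sum_j c_jz_j=0\Big\}.
\]

\begin{main}
The following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] the system \eqref{sys} is partition regular;
\item[\rm(ii)] there are a real number $t_\infty>0$ and, for every prime $p$, an element $t_p\in\Q_p^\times$, such that $A(t_\infty)$ and all the $A(t_p)$ satisfy the columns condition;
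\item[\rm(iii)] for every finite colouring of $\Q_{>0}$ there is $t\in\Q_{>0}$, of any colour, such that the linear system $A(t)x=0$ has a monochromatic solution.
\end{enumerate}
When they hold, \eqref{sys} is injectively partition regular unless there are $i\neq j$ with $\alpha_i=\alpha_j$ and $z_i=z_j$ on $V$. In that case every solution has $x_i=x_j$.
\end{main}

Rado's theorem is the case in which all the monomials are $1$. The theorem of \cite{LB12} follows by taking one equation and all $t_v=1$. But the $t_v$ need not come from a rational number, and the blocks may change with $v$. For example, for every $H$ the system
\begin{equation}\label{example}
y^5x_{h+5}+y^4x_{h+4}+y^3x_{h+3}=19\,(y^2x_{h+2}+yx_{h+1}+x_h),\qquad 0\leq h<H,
\end{equation}
is injectively partition regular, although for $H\geq32$ no rational value of $y$ turns it into a partition regular linear system. The theorem also shows that the partition regularity of \eqref{sys} is decidable, and it disproves the conjecture of \cite{FM} on systems.

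The difficult implication is (ii)$\Rightarrow$(iii). After a rescaling, we take $t$ to be a quotient of two primes which approximates all the $t_v$, and we count solutions. For a general system this involves Gowers norms of arbitrarily high order, so we use the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and the equidistribution theory of Green and Tao \cite{GT12}. We prove that the nilsequence approximation of a colour class survives dilation by powers of most primes. We also prove that different dilations of nilsequences become independent, except for their real and $p$-adic parts. What remains is an integral over the adeles, and (ii) makes it positive.

The use of dilations by primes to remove irrational frequencies goes back to Daboussi and K\'atai \cite{Ka}. Frantzikinakis and Host \cite{FH} developed it for nilsequences and applied it to partition regularity; see \cite{Fr,ZZ} for related recent arguments.

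The paper has four sections. Section 1 contains the combinatorial part, including (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(i). Section 2 develops the analytic tools in nonstandard language. Section 3 completes the proof and derives its consequences. Section 4 shows that the shape of \eqref{sys} cannot simply be relaxed.

\section{The Columns Condition and Partition Regularity}

We first restate the columns condition in terms of kernels and prove a full rank form of Rado's theorem. Then we prove the two easier implications of the Main Theorem.

\subsection{Rado subspaces}

For a field $\F\supseteq\Q$ and $t\in\F^\times$, the kernel of $A(t)$ is
\[
V(t)=\{(t^{-d_j}z_j)_j:z\in V\otimes\F\}.
\]

\begin{defn}\label{rado}
A subspace $W\subseteq\F^k$ is a {\bfseries Rado subspace} if there are a partition of $\{1,\dots,k\}$ into nonempty sets $I_1,\dots,I_\ell$ and vectors $w^1,\dots,w^\ell\in W$ such that $w^i$ equals $1$ on $I_i$ and $0$ on $I_{i+1}\cup\dots\cup I_\ell$.
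\end{defn}

A matrix satisfies the columns condition if and only if its kernel is a Rado subspace. This property is unaffected by extending the field, and it passes to projections onto a subset of the coordinates.

\begin{lem}\label{poly}
There is a polynomial $P\in\Q[T]$, computable from \eqref{sys}, such that for every field $\F\supseteq\Q$ and $t\in\F^\times$, the matrix $A(t)$ satisfies the columns condition if and only if $P(t)=0$. Moreover either $P=0$ or $P(0)\neq0$.
\end{lem}

\begin{proof}
Fix an ordered partition. The condition says that, for each block $I$, the vector $\sum_{j\in I}t^{d_j}c_j$ is killed by the rational linear forms which kill the $c_j$ of the earlier blocks. This amounts to the vanishing at $t$ of finitely many rational polynomials, hence of their greatest common divisor. Multiply these divisors over all ordered partitions. If the product is nonzero, remove its factors $T$.
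\end{proof}

Call a vector \emph{monic} if its first nonzero coordinate is $1$. The next lemma is a vector form of Deuber's approach to Rado's theorem \cite{De}.

\begin{lem}\label{deuber}
Let $W\subseteq\F^k$ be a Rado subspace and $\kappa\in\N$. There are $h$ and a finite set $\mathcal Z$ of $k\times h$ matrices over $\F$, all with column space $W$ and monic rows, such that for every $\kappa$-colouring of $\F^h$ some member of $\mathcal Z$ has all its rows of one colour.
\end{lem}

\begin{proof}
Extend the list in Definition \ref{rado} to a list $w^1,\dots,w^b$ which spans $W$. Let $E$ consist of $0$ and all the entries of these vectors.

\medskip
{\bfseries Claim:} For every $a\geq1$ there are $h$ and a finite set $S\subseteq\F^h$ of monic vectors with the following property. For every $\kappa$-colouring of $S$ there are linearly independent $v_1,\dots,v_a$ such that each set $S_i=v_i+\sum_{i'>i}Ev_{i'}$ is a monochromatic subset of $S$.
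\medskip

For $a=1$ take $h=1$ and $S=\{1\}$. Suppose that $h,S$ work for $a$. Let $E'$ be the finite set of all entries of the vectors $\sum_{i\leq a}e_iv_i$ with $e_i\in E$, $v_i\in S$. By the multidimensional Hales--Jewett theorem \cite{HJ}, for large $H$ every $\kappa$-colouring of $\{1\}\times(E')^H$ has a monochromatic subset $v_0+\phi((E')^h)$. Here $\phi(x)=\sum_i x_i1_{J_i}$, where the $J_i$ are disjoint nonempty sets of the last $H$ coordinates with $\min J_1<\dots<\min J_h$.

There are finitely many such maps $\phi$. Each is linear and injective, and sends monic vectors to monic vectors. The union of $\{1\}\times(E')^H$ and all the sets $\phi(S)$ works for $a+1$: choose $v_0$ and $\phi$, pull the colouring back to $S$ by $\phi$, and take $v_0,\phi(v_1),\dots,\phi(v_a)$. This proves the claim.

Apply the claim with $a=\kappa b$. As $0\in E$, we can keep $b$ of the vectors, renamed $v_1,\dots,v_b$, so that all the sets $S_i$ have the same colour. The matrix $\sum_{i\leq b}w^iv_i$ (columns times rows) has column space $W$, and its $j$-th row lies in $S_i$ when $j\in I_i$. So we let $\mathcal Z$ consist of the matrices with column space $W$ and rows in $S$.
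\end{proof}

We will use the following observation. Given finitely many real vectors whose first nonzero coordinates are positive, there is a closed cube $O\subseteq\R^h$ on which all the corresponding linear forms take values in $(0,1)$. Indeed, take a small cube around $(\epsilon,\epsilon^2,\dots,\epsilon^h)$ with $\epsilon>0$ small.

\subsection{Necessity of the local conditions}

The following is Rado's argument, with a compact group in place of the last nonzero digit.

\begin{prop}\label{necessity}
Condition {\rm(i)} implies condition {\rm(ii)}.
\end{prop}

\begin{proof}
For $v=p$ let $G=\Q_p^\times$ and $\pi=p$. For $v=\infty$ let $\Q_v=\R$, $G=\R_{>0}$ and $\pi=2$. The group $\widehat G=\varprojlim_l G/\pi^{l!\Z}$ is compact and metrizable. The map $G\to\widehat G$ is continuous and injective, and $\widehat G/G\cong\Zh/\Z$ is torsion free.

Colour $\N$ by finer and finer finite partitions of $\widehat G$. By (i) and compactness, there is a sequence of solutions along which all the variables tend to one element $\theta\in\widehat G$. Put $z_j=x_j\mathbf y^{\alpha_j}$. Passing to a subsequence, we may assume that every ratio $z_j/z_i$ converges in $\Q_v\cup\{\infty\}$. Put $i,j$ in the same block when the limit is finite and nonzero. Order the blocks so that $z_j/z_i\to0$ when the block of $i$ precedes that of $j$.

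If $i,j$ are in the same block, the limit of $z_j/z_i$ belongs to $G$ and equals $\theta^{d_j-d_i}$. If $\theta\in G$, put $t=\theta$. Otherwise torsion freeness forces $d_j$ to be constant on each block, and we put $t=1$. In both cases $z_j/z_i\to t^{d_j-d_i}$ within a block.

Fix a block $I$ and $i\in I$. Divide $\sum_jc_jz_j=0$ by $z_i$, reduce modulo the span of the columns of the earlier blocks, and pass to the limit. We find that $\sum_{j\in I}t^{d_j}c_j$ lies in that span.
\end{proof}

\subsection{From a parameter to monochromatic variables}

\begin{defn}
A vector $x\in V(t)$ is {\bfseries separated} if $x_i\neq x_j$ whenever $d_i=d_j$ and the coordinates $z_i,z_j$ are different linear forms on $V$.
\end{defn}

As in \cite{LB12}, the next proof uses a multiplicatively idempotent ultrafilter. It also uses the known link between multiplicatively large sets and colourings, for which see \cite{Ch}.

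\begin{prop}\label{soft}
Condition {\rm(iii)} implies condition {\rm(i)}. If {\rm(iii)} holds with separated solutions, then the assertion on injectivity in the Main Theorem holds too.
\end{prop}

\begin{proof}
Say that $C\subseteq\N$ \emph{absorbs} a finite colouring $\chi$ of $\Q_{>0}$ if, for every finite $\chi$-monochromatic set $Y$, there are arbitrarily large $\lambda\in\Q_{>0}$ with $\lambda Y\subseteq C$.

Every multiplicatively piecewise syndetic set $E$ absorbs some colouring. Indeed, exhaust $\Q_{>0}$ by increasing finite sets $Y_l$. Piecewise syndeticity gives a finite set $B\subseteq\N$, numbers $\lambda_l\to\infty$ and maps $\chi_l:Y_l\to B$ with $\chi_l(x)\lambda_lx\in E$ for $x\in Y_l$. A pointwise limit of a subsequence of the $\chi_l$ is absorbed by $E$.

Fix a finite partition of $\N$. Taking a common refinement, choose a colouring $\chi$, with $\kappa_0$ colours, which is absorbed by every cell that absorbs some colouring. Let $\U$ be a minimal idempotent of $(\beta\N,\odot)$. It contains every set $b\N$. Each of its members is piecewise syndetic and contains all finite products of a sequence which grows as fast as we wish \cite{HS}. Hence, for every $t\in\Q_{>0}$, there is a cell $C_t$ such that
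\[
E_t=\{q\in\N:tq\in C_t\}\in\U,
\]
and $C_t$ absorbs $\chi$.

Choose $H$ so that every $\kappa_0$-colouring of $\{1,\dots,k\}^H$ has a monochromatic combinatorial line, and put $\kappa=\kappa_0^{k^H}2^{k^22^H}$. By compactness there is a finite set $\Theta\subseteq\Q_{>0}$ such that, for all $\kappa$-colourings, (iii) holds with $t\in\Theta$. The same is true of the separated version.

Choose numbers $q_{i,h}$ ($i\leq n$, $h\leq H$) all of whose finite products lie in $\bigcap_{t\in\Theta}E_t$. For nonempty $S\subseteq\{1,\dots,H\}$ put $\mathbf q_S=(\prod_{h\in S}q_{i,h})_{i\leq n}$. By rapid growth we may assume that $\mathbf q_S$ has distinct entries, and that $\mathbf q_S^{\alpha_i-\alpha_j}\neq1$ when $\alpha_i\neq\alpha_j$. For a word $w\in\{1,\dots,k\}^H$ put
\[
\pi(w)=\prod_{h=1}^H\mathbf q_{\{h\}}^{-\alpha_{w_h}}.
\]
Colour $x\in\Q_{>0}$ by the function $w\mapsto\chi(x\pi(w))$, together with the parities of $\lfloor\log x/\log\rho\rfloor$ for all the numbers $\rho=\mathbf q_S^{\alpha_i-\alpha_j}\neq1$. This uses at most $\kappa$ colours, so there are $t\in\Theta$ and a monochromatic $x'\in V(t)$.

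The function $w\mapsto\chi(x'_j\pi(w))$ does not depend on $j$. Take a line on which it is constant, and let $S$ be the set of variable positions. On the $j$-th word of the line, $\pi$ has the value $b\,\mathbf q_S^{-\alpha_j}$ with $b$ independent of $j$. Put
\[
x_j=\lambda\, b\,x'_j\,\mathbf q_S^{-\alpha_j},\qquad \mathbf y=t\,\mathbf q_S.
\]
Then $x_j\mathbf y^{\alpha_j}=\lambda b\,t^{d_j}x'_j$, so \eqref{sys} holds. The $y_i$ are distinct elements of $C_t$. Since $C_t$ absorbs $\chi$, we can choose $\lambda$ so that the $x_j$ lie in $C_t$ and exceed all the $y_i$.

Finally, $x_i=x_j$ means $x'_i/x'_j=\mathbf q_S^{\alpha_i-\alpha_j}$. The parities exclude this if $\alpha_i\neq\alpha_j$. If $\alpha_i=\alpha_j$ and $x'$ is separated, it happens only when $z_i=z_j$ on $V$.
\end{proof}

\section{Nonstandard Tools}

This section does not refer to the system \eqref{sys}. Its two main results are Proposition \ref{indep}, on the independence of dilated nilsequences, and the Dilation Theorem \ref{dilation}.

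We work in a countably saturated nonstandard universe and use Loeb measures. All bounds and implied constants are standard. For an infinite $N$ put $[N]=\{1,\dots,\lfloor N\rfloor\}$. Functions on $[N]$ are extended by zero, and $\|\cdot\|_2$ is the $L^2$ norm for the Loeb probability on $[N]$. When we take norms or integrals, a bounded internal function is identified with its standard part. For standard $a\in\N$ and $g$ on $[N]$, the function
\[
T_ag(n)=g(an)
\]
is always regarded as a function on $[N/a]$.

\subsection{Nilsequences}

Nilmanifolds $G/\Gamma$ are standard, with $G$ connected and simply connected, and they carry a rational filtration as in \cite{GT12}. A \emph{nilsequence} on $\sZ^r$ is a function $u\mapsto\Psi(\g(u)\Gamma)$, where $\Psi$ is a standard real Lipschitz function and $\g$ is an internal polynomial sequence for the filtration. All degrees are allowed. Nilsequences form a unital algebra, and they are preserved by integer linear substitutions.

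Let $\Pi$ be the orthogonal projection of $L^2([N])$ onto the closure of the nilsequences. It is a conditional expectation. Put
\[
\nil g=\|\Pi g\|_2.
\]
The inverse theorem \cite{GTZ} and its converse \cite[Appendix G]{GTZ4} give the following.

\begin{thm}[Green--Tao--Ziegler]\label{inverse}
A bounded internal function $g$ on $[N]$ has $\nil g=0$ if and only if the Gowers norm $\|g\|_{U^m[N]}$ is infinitesimal for every standard $m$.
\end{thm}

\begin{lem}\label{gvn}
Let $\ell_1,\dots,\ell_e$ be standard integer linear forms in $r$ variables which are nonzero and pairwise nonproportional. Let $B\subseteq[-KN,KN]^r$ be an internal box, and let $b_i\in\sZ$ satisfy $|b_i|\leq KN$. Let $g_i$ be internal functions on $[N_i]$ with $|g_i|\leq1$, where $N/K\leq N_i\leq KN$. Then
\[
\st\Big|N^{-r}\sum_{u\in B}\prod_i g_i(b_i+\ell_i(u))\Big|\leq K'\min_i\nil{g_i},
\]
where $K'$ depends only on $K$ and on the forms.
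\end{lem}

\begin{proof}
The generalized von Neumann theorem \cite[Section 4 and Proposition 7.1]{GT10} says that the normalized sum is infinitesimal if all the Gowers norms of one of the functions are infinitesimal. By Theorem \ref{inverse} we may therefore replace $g_i$ by a bounded internal lifting of $\Pi g_i$. Now bound the other factors by $1$, and note that $\ell_i$ takes each value $O(N^{r-1})$ times on $B$.
\end{proof}

A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$. For $e\geq1$ let $\mathfrak M_e$ be the $\Q$-vector space of hyperreals of the form $a/q+O(N^{-e})$, with $a\in\sZ$ and $q\in\N$ standard. A polynomial $\sum_{\mathbf i}\beta_{\mathbf i}u^{\mathbf i}$ is \emph{$N$-major} if $\beta_{\mathbf i}\in\mathfrak M_{|\mathbf i|}$ for all $\mathbf i\neq0$. This notion does not change if $N$ is replaced by a comparable number. It is also invariant, in both directions, under substitutions $u\mapsto u_0+Qu$ with $u_0\in\sZ^r$, $u_0=O(N)$ and $Q\in\N$ standard.

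\begin{thm}[Green--Tao]\label{equi}
Fix $r$.
\begin{enumerate}
\item[\rm(a)] Given $G/\Gamma$, a continuous function $\Psi$ on it and a standard $\delta>0$, there is a finite set of nonzero horizontal characters with the following property. If $N$ is infinite, $\g$ is an internal polynomial sequence, and the mean of $\Psi(\g(u)\Gamma)$ on $[N]^r$ differs from $\int\Psi$ by more than $\delta$, then $\eta\circ\g$ is $N$-major for some $\eta$ in the set.
\item[\rm(b)] Given an infinite $N$ and finitely many nilsequences $\Phi_d$ on $\sZ^r$, there are $Q\in\N$, a nilmanifold $G/\Gamma$, an internal polynomial sequence $\g$ and bounded continuous functions $\Psi_d$ on $\R^r\times(\Z/Q\Z)^r\times G/\Gamma$ such that
\[
\Phi_d(u)\approx\Psi_d\big(u/N,\ u\bmod Q,\ \g(u)\Gamma\big)\qquad\text{for all }u=O(N),
\]
and $\eta\circ\g$ is not $N$-major for any nonzero horizontal character $\eta$.
\end{enumerate}
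\end{thm}

These are \cite[Theorems 8.6 and 10.2]{GT12} for boxes with equal sides, in the limit form of \cite[Appendix D]{GTZ}. To obtain our formulation of (b), put all the $\Phi_d$ on one product nilmanifold, and factor the polynomial sequence into a smooth, a totally equidistributed and a periodic rational factor. In exponential coordinates the smooth factor is a polynomial in $u/N$ with finite coefficients. It and the rational factor are absorbed into $\Psi_d$, after the lattice of the middle factor is replaced by a subgroup of finite index.

\subsection{Local means}

Let $R$ be the ring $\R\times\Zh$, with the product of Lebesgue measure and Haar probability. We write $\xi=(\xi_\infty,\xi_f)$ for its elements. Fix an infinite $N$. The \emph{position} of a point $u\in\sZ^r$ with $u=O(N)$ is
\[
\pos(u)=\big(\st(u/N),\ (u\bmod Q)_{Q\in\N}\big)\in R^r.
\]
Give each such point the mass $N^{-r}$. Then $\pos$ sends the resulting Loeb measure to the measure of $R^r$.

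\begin{defn}
The {\bfseries local mean} $\overline\Phi\in L^\infty(R^r)$ of a bounded internal function $\Phi$ on $\sZ^r$ is its conditional expectation given the position. It is determined by
\[
\int_{B\times(b+Q\Zh^r)}\overline\Phi=\st\ N^{-r}\sum_{u\in NB,\ u\equiv b\ (Q)}\Phi(u)
\]
for all standard cubes $B$ and standard residue classes $b\bmod Q$.
\end{defn}

By a \emph{truncated nilsequence} we mean a nilsequence multiplied by the indicator of $N\Delta$, where $\Delta\subseteq\R^r$ is a standard convex polyhedron.

\begin{lem}\label{sublattice}
Let $\Phi$ be a truncated nilsequence with $\Delta$ bounded. There is $Q\in\N$ such that, for all $b_1,\dots,b_r\in\N$ coprime to $Q$,
\[
\frac{b_1\cdots b_r}{N^r}\sum_{u:\ b_i\mid u_i\ \forall i}\Phi(u)\approx\frac1{N^r}\sum_u\Phi(u).
\]
\end{lem}

\begin{proof}
Use Theorem \ref{equi}(b). By part (a) and the invariance of major polynomials, $\g(u)\Gamma$ is equidistributed on every set $\{u\in NB:u\equiv b\ (Q')\}$ with $B,Q'$ standard. Hence
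\begin{equation}\label{mean}
\overline\Phi(\xi)=1_\Delta(\xi_\infty)\int_{G/\Gamma}\Psi(\xi_\infty,\ \xi_f\bmod Q,\ x)\,dx.
\end{equation}
This depends on $\xi_f$ only modulo $Q$. The lemma follows by the Chinese remainder theorem.
\end{proof}

\begin{defn}
Let $\tau=(t_\infty,\tau_f)\in\R_{>0}\times\Zh^\times$. A {\bfseries $\tau$-sequence} is a sequence of distinct pairs $(p_l,q_l)$ of standard primes, with $p_l\neq q_l$, such that
\[
p_l/q_l\to t_\infty\ \text{ in }\R,\qquad p_l\to1\ \text{ and }\ q_l\to\tau_f^{-1}\ \text{ in }\Zh.
\]
A set of standard primes is {\bfseries thin} if the sum of their reciprocals converges.
\end{defn}

\begin{lem}\label{primes}
For every $\tau$ and every thin set there is a $\tau$-sequence which avoids that set.
\end{lem}

\begin{proof}
Fix $Q\in\N$ and $0<\sigma<1$. Consider the primes $p\equiv1\ (Q)$ in $[t_\infty2^i,(1+\sigma)t_\infty2^i]$ and the primes $q\equiv\tau_f^{-1}\ (Q)$ in $[2^i,(1+\sigma)2^i]$. By the prime number theorem in progressions, each of these two sets has reciprocal sum $\gg1/i$ for large $i$. As $\sum1/i$ diverges, for infinitely many $i$ both sets have at least two members outside the thin set. Now take $Q=l!$ and $\sigma=1/(l+1)$, and choose $i$ increasing rapidly with $l$.
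\end{proof}

Given a $\tau$-sequence and $D\in\N$, we put
\[
a_{l,d}=p_l^{D-d}q_l^{\,d}\quad(0\leq d\leq D),\qquad M_l=N/p_l^D.
\]

\begin{prop}\label{indep}
Let $\Phi_0,\dots,\Phi_D$ be truncated nilsequences on $\sZ^r$, and let $B\subseteq\R^r$ be a standard cube. Then
\[
\lim_{l\to\infty}\ \st\ M_l^{-r}\sum_{u\in M_lB}\ \prod_{d=0}^D\Phi_d(a_{l,d}u)=\int_{B\times\Zh^r}\prod_{d=0}^D\overline{\Phi_d}(\tau^{-d}\xi)\,d\xi .
\]
\end{prop}

\begin{proof}
Take $Q,\g,\Psi_d$ from Theorem \ref{equi}(b).

\medskip
{\bfseries Claim:} Fix a standard cube $B'$ and a class $b\bmod Q$. As $l\to\infty$, the points $(\g(a_{l,d}u)\Gamma)_{0\leq d\leq D}$, with $u\in M_lB'$ and $u\equiv b\ (Q)$, become equidistributed in $(G/\Gamma)^{D+1}$.
\medskip

Suppose not. For each $l$, the number $M_l$ is comparable to $N$. So Theorem \ref{equi}(a) and the pigeonhole principle give horizontal characters $\eta_0,\dots,\eta_D$, not all zero, such that $\sum_d\eta_d(\g(a_{l,d}u))$ is $N$-major for infinitely many $l$. Let $\beta_{d,\mathbf i}$ be the coefficient of $u^{\mathbf i}$ in $\eta_d\circ\g$. For $\mathbf i\neq0$ and these $l$,
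\[
\sum_{d=0}^D(q_l/p_l)^{d|\mathbf i|}\,\beta_{d,\mathbf i}\in\mathfrak M_{|\mathbf i|}.
\]
The positive rationals $q_l/p_l$ are distinct. Inverting a Vandermonde matrix over $\Q$, we get $\beta_{d,\mathbf i}\in\mathfrak M_{|\mathbf i|}$ for every $d$. Thus every $\eta_d\circ\g$ is $N$-major, a contradiction. This proves the claim.

We have $a_{l,d}u/N=(q_l/p_l)^d\,u/M_l$, and $a_{l,d}\equiv\tau_f^{-d}\ (Q)$ for large $l$. Split the sum into classes modulo $Q$, and split $B$ into small cubes $B'$. On each piece, replace the first argument of $\Psi_d$ by $t_\infty^{-d}$ times the centre of $B'$, and apply the claim. Let $\Delta_d$ be the polyhedra of the truncations. The cubes which meet the boundary of some $t_\infty^d\Delta_d$ have total volume tending to zero with the mesh. Letting the mesh tend to zero and using \eqref{mean}, we obtain the stated limit.
\end{proof}

\subsection{The Dilation Theorem}\label{secdil}

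Fix an infinite $\nu\in{}^*\N$ and let $\Omega$ be the set of divisors of $\nu!$. We write $\int\cdot\,ds$ for the integral with respect to the uniform Loeb probability on $\Omega$. For standard $a$ the set $a\Omega\triangle\Omega$ has infinitesimal relative size, so this integral is invariant under $s\mapsto as$. Put $N_s=(\nu!)^2/s$. Given $C\subseteq\N$, define
\[
f_s(n)=1_{{}^*C}(sn)\qquad(n\in[N_s]).
\]
Then $T_af_s=f_{as}$. A \emph{family of nilsequences} is an internal family $(F_s)_{s\in\Omega}$ in which $F_s$ is the restriction to $[N_s]$ of a nilsequence with values between $0$ and $1$.

\begin{thm}[Dilation Theorem]\label{dilation}
For every standard $\epsilon>0$ and $D\in\N$ there are a family of nilsequences $(F_s)$ and a thin set of primes such that
\[
\int\nil{T_a(f_s-F_s)}\,ds\leq\epsilon
\]
whenever $a$ is a product of at most $D$ primes outside the thin set. The primes may be repeated, and $a=1$ is allowed.
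\end{thm}

We begin with $a=1$. There are countably many filtered nilmanifolds. On each of them choose a countable, uniformly dense set of Lipschitz functions. The nilsequences given by the first $i$ resulting pairs form an internal set $\mathcal N_i$. For any bounded internal family $(g_s)$,
\[
\nil{g_s}^2=\|g_s\|_2^2-\lim_{i\to\infty}\ \inf_{F\in\mathcal N_i}\|g_s-F\|_2^2,
\]
so $\nil{g_s}$ is measurable in $s$. For $g_s=f_s$, choose internally a member of $\mathcal N_i$ which attains the internal infimum up to $1/\nu$, and clip its values to $[0,1]$. For each $s$ these functions tend to $\Pi f_s$ in $L^2$. By dominated convergence, for every $\delta>0$ there is a family of nilsequences with
\begin{equation}\label{approx}
\int\nil{f_s-F_s}^2\,ds\leq\delta^2.
\end{equation}

The case of one prime rests on Elliott's dual form of the Tur\'an--Kubilius inequality \cite[Chapter 4]{El}, which here is just Bessel's inequality.

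\begin{lem}\label{oneprime}
If \eqref{approx} holds, then $\int\nil{T_p(f_s-F_s)}\,ds\leq2\delta$ for all primes $p$ outside a thin set.
\end{lem}

\begin{proof}
The functions $(p1_{p\mid n}-1)/\sqrt{p-1}$ are orthonormal in $L^2([N_s])$. Put
\[
e_p(s)=\|T_p(f_s-F_s)\|_2^2-\|f_s-F_s\|_2^2.
\]
Bessel's inequality for $(f_s-F_s)^2$ gives $\sum_pe_p(s)^2/(p-1)\leq1$. Hence the primes with $\int e_p\,ds>\delta^2$ form a thin set.

Put $U(s)=\|f_s-\Pi f_s\|_2^2$. Since $F_s$ and $T_pF_s$ are nilsequences, Pythagoras' theorem gives
\[
e_p(s)=\nil{T_p(f_s-F_s)}^2-\nil{f_s-F_s}^2+U(ps)-U(s).
\]
The last two terms cancel on integration, and the lemma follows.
\end{proof}

This lemma cannot be iterated directly, because an error which is small on average may be large on the multiples of $p$. We get around this with operators which turn small average errors into uniformly small errors.

\begin{defn}
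An {\bfseries elementary operator} is given by an integer $m\geq0$ and two disjoint families $\mathcal S,\mathcal S'$ of nonempty subsets of $\{1,\dots,m\}$. For every infinite $N$, it sends an internal function $g$ on $[N]$ to the following function on $[N]$:
\[
n\longmapsto\E_{h\in[-N,N]^m}\prod_{S\in\mathcal S}g(n+h_S)\prod_{S\in\mathcal S'}1_{[N]}(n+h_S),\qquad h_S=\sum_{i\in S}h_i.
\]
An {\bfseries averaging operator} is a standard real linear combination of elementary operators.
\end{defn}

Every averaging operator $\A$ has a constant $K\geq1$ such that, for all infinite $N$ and all internal $g,g'$ on $[N]$ with values between $0$ and $1$,
\begin{equation}\label{operator}
|\A g|\leq K,\qquad \st\max_n|\A g(n)-\A g'(n)|\leq K\nil{g-g'},\qquad \Pi\A g=\A g.
\end{equation}
The second assertion follows by telescoping from Lemma \ref{gvn}, applied for fixed $n$ to the forms $h_S$. For the third, apply that lemma to the forms $n$ and $n+h_S$. It shows that $\A g$ is orthogonal to every bounded function killed by $\Pi$, and in particular to $\A g-\Pi\A g$.

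The next lemma is the usual argument with dual functions; compare \cite{Ta}.

\begin{lem}\label{dual}
For every $\epsilon>0$ there is an averaging operator $\A$ with $\int\nil{f_s-\A f_s}\,ds\leq\epsilon$.
\end{lem}

\begin{proof}
Let $\A_m$ be the elementary operator for which $\mathcal S$ consists of all the nonempty subsets of $\{1,\dots,m\}$. Then $\E_{n\in[N]}\,g(n)\A_mg(n)$ is comparable to $\|g\|_{U^m[N]}^{2^m}$. Pointwise products of averaging operators are averaging operators. So is $g\mapsto\A_m(g-\A g)$, for every averaging operator $\A$. Both facts follow by expanding the products and using new variables $h_i$ in each factor.

Regard $f$ as a function on the Loeb space of pairs $(s,n)$, where $s$ is uniform in $\Omega$ and $n$ is uniform in $[N_s]$. The functions $\A f:(s,n)\mapsto\A f_s(n)$ form a unital algebra of bounded functions. Let $\tilde f$ be the conditional expectation of $f$ on the $\sigma$-algebra which they generate. By the Weierstrass theorem, $\tilde f$ is the $L^2$ limit of a uniformly bounded sequence $\A^{(i)}f$.

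Put $g^{(i)}=f-\A^{(i)}f$, and let $g$ be a bounded internal lifting of $f-\tilde f$. The function $\A_mg^{(i)}$ belongs to our algebra, so $\langle g,\A_mg^{(i)}\rangle=0$. Since $g^{(i)}\to g$ boundedly in $L^2$, we get $\langle g,\A_mg\rangle=0$ for all $m$. Thus, for almost every $s$, all the Gowers norms of $g_s$ are infinitesimal, and $\nil{g_s}=0$. Therefore
\[
\int\nil{g^{(i)}_s}\,ds\leq\int\|g_s^{(i)}-g_s\|_2\,ds\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{dilation}]
Take $\A$ from Lemma \ref{dual} and $K$ from \eqref{operator}. Put $\delta=\epsilon/K$, choose $(F_s)$ satisfying \eqref{approx}, and take the thin set of Lemma \ref{oneprime}.

\medskip
{\bfseries Claim:} For each $s$ there is a standard $P_0$ such that, if $p>P_0$ is prime and $b\in\N$ has no prime factor $\leq P_0$, then
\begin{equation}\label{exact}
\|T_b\A T_pF_s-T_{pb}\A F_s\|_2=0,\qquad\|T_b(\A F_s-F_s)\|_2=\|\A F_s-F_s\|_2.
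\end{equation}

Indeed, $\A T_pF_s(bn)$ is given by the formula for $\A F_s(pbn)$ with the $h_i$ restricted to multiples of $p$. Expand the squares of the norms. Every term is an average of one of finitely many truncated nilsequences in variables $(n,h,h')$. These nilsequences do not depend on $p$ or $b$, but some of the variables are restricted to multiples of $p$, $b$ or $pb$. For $P_0$ large, Lemma \ref{sublattice} allows us to remove all these restrictions. This gives both identities.

The set of $s$ for which a given $P_0$ works is measurable, since it is defined by countably many equalities between standard parts of internal functions. These sets increase to $\Omega$. Fix a $P_0$ which works outside a set of measure at most $\delta$, and add the primes up to $P_0$ to the thin set.

Suppose that $p$ and the prime factors of $b$ lie outside the thin set. When \eqref{exact} holds, the uniform estimate in \eqref{operator} gives
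\[
\|T_b\A f_{ps}-T_{pb}\A f_s\|_2\leq K\nil{T_p(f_s-F_s)}+K\nil{f_s-F_s}.
\]
For the other $s$ the left side is at most $2K$. So its integral is at most $5\epsilon$.

Now let $a=p_1\cdots p_e$ with $e\leq D$. Apply the last bound with $p=p_i$, with $b=p_{i+1}\cdots p_e$, and with $s$ replaced by $p_1\cdots p_{i-1}s$. Summing over $i$, we get
\[
\int\|\A f_{as}-T_a\A f_s\|_2\,ds\leq5D\epsilon.
\]
Finally, write
\[
T_a(f_s-F_s)=(f_{as}-\A f_{as})+(\A f_{as}-T_a\A f_s)+T_a(\A f_s-\A F_s)+T_a(\A F_s-F_s).
\]
The integrals of $\nil\cdot$ of the first three terms are at most $\epsilon$, $5D\epsilon$ and $\epsilon$. By \eqref{exact} and the identity $\Pi\A F_s=\A F_s$, that of the fourth is at most
\[
2K\delta+\int\nil{\A F_s-F_s}\,ds\leq2K\delta+(K\delta+\epsilon+\delta)\leq5\epsilon.
\]
The total is at most $(5D+7)\epsilon$. Rescaling $\epsilon$ completes the proof.
\end{proof}

\section{Partition Regularity of Nonlinear Systems}

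We now assume (ii) and prove (iii) with separated solutions. By Propositions \ref{necessity} and \ref{soft}, this will prove the Main Theorem. Notice that both the hypothesis and the conclusion depend only on $V$ and on the degrees $d_j$.

\subsection{Reductions}

Suppose first that $V(t)$ is a Rado subspace for some $t\in\Q_{>0}$. Given a finite colouring $\chi$ of $\Q_{>0}$, apply Lemma \ref{deuber} over $\Q$. Choose $\eta\in\Q^h$ whose scalar products with the distinct rows of the matrices in $\mathcal Z$ are positive and distinct. Colour a row $v$ by $\chi(v\cdot\eta)$. Some $Z\in\mathcal Z$ has monochromatic rows, and $Z\eta\in V(t)$ is a monochromatic solution. It is separated because $Z$ has column space $V(t)$.

From now on suppose that there is no such rational $t$. Then the polynomial $P$ of Lemma \ref{poly} is nonzero. All the $t_p$ are roots of $P$, so all but finitely many are $p$-adic units. Put $\rho=\prod_pp^{v_p(t_p)}$, and replace $V$ by $V(\rho)$ and $t_v$ by $t_v/\rho$. We may thus assume that
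\[
\tau=\big(t_\infty,(t_p)_p\big)\in\R_{>0}\times\Zh^\times,
\]
and that only finitely many minimal polynomials over $\Q$ occur among the $t_p$.

By Definition \ref{rado}, no coordinate vanishes on $V$. Suppose that $z_i=\lambda z_j$ on $V$. Fix $v$, and take the vector $w\in V(t_v)$ attached to the later of the blocks containing $i$ and $j$. One of $w_i,w_j$ is $1$ and the other is $0$ or $1$. Since $w_i=\lambda t_v^{d_j-d_i}w_j$, both are $1$. Hence $\lambda=t_v^{d_i-d_j}$ for every $v$.

If $d_i\neq d_j$, then $\lambda$ is positive and all its valuations are divisible by $d_i-d_j$. This makes $t_\infty$ rational, which we have excluded. So $d_i=d_j$ and $\lambda=1$. We may delete such repeated coordinates, and restore them at the end.

Parametrizing $V$, we arrive at the following situation. There are nonzero, pairwise nonproportional integer linear forms $L_1,\dots,L_k$ such that $u\mapsto(L_j(u))_j$ is an isomorphism from $\Q^r$ to $V$. Fix $D\in\N$ with $D\geq\max_jd_j$.

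\subsection{The adelic integral}

Let $N$ be infinite, and let $g$ be an internal function on $[N]$ with values between $0$ and $1$. Put
\[
g^{[d]}(u)=\prod_{j:\ d_j=d}g(L_j(u)),\qquad J(g)=\int_{R^r}\prod_{d=0}^D\overline{g^{[d]}}(\tau^{-d}\xi)\,d\xi.
\]
The integrand vanishes unless $0\leq t_\infty^{-d_j}L_j(\xi_\infty)\leq1$ for all $j$, so it is supported in a fixed compact set. We have
\begin{equation}\label{Jcont}
|J(g)-J(g')|\leq K\nil{g-g'},
\end{equation}
with $K$ independent of $N,g,g'$. To see this, replace $g$ and $g'$ by liftings of $\Pi g$ and $\Pi g'$ with values between $0$ and $1$. By Lemma \ref{gvn}, applied on each cube and residue class, the local means do not change. Then use the fact that conditional expectation contracts $L^1$.

The hypothesis (ii) enters through a form of Rado's theorem over $R$. For an $r\times h$ matrix $X$ over $R$, put $v_j(X)=\tau^{-d_j}L_jX\in R^h$.

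\begin{lem}\label{adelic}
For every $\kappa$ there are $h$, a finite set $\mathcal X$ of $r\times h$ matrices over $R$ and a closed cube $O\subseteq\R^h$ such that:
\begin{enumerate}
\item[\rm(a)] for each $X\in\mathcal X$ there is a matrix $X'$ over $R$ for which $XX'$ is a positive integer multiple of the identity;
\item[\rm(b)] $v_j(X)_\infty\cdot\eta\in(0,1)$ for all $j$, all $X\in\mathcal X$ and all $\eta\in O$;
\item[\rm(c)] for every $\kappa$-colouring of the vectors $v_j(X)$ there is $X\in\mathcal X$ for which $v_1(X),\dots,v_k(X)$ have the same colour.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_1,\dots,P_e$ be the minimal polynomials of the $t_p$. Put $\F_i=\Q[T]/(P_i)$, and let $\theta_i$ be the class of $T$. Put also $\F_0=\R$ and $\theta_0=t_\infty$. Each $V(\theta_i)$ is a Rado subspace, because for $i\geq1$ there is an embedding $\F_i\to\Q_p$ with $\theta_i\mapsto t_p$. Grouping the primes by the minimal polynomial of $t_p$, we get a unital ring homomorphism
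\[
\F_0\times\dots\times\F_e\longrightarrow R\otimes\Q,\qquad(\theta_0,\dots,\theta_e)\longmapsto\tau.
\]

Apply Lemma \ref{deuber} to $V(\theta_0),\dots,V(\theta_e)$ in turn, and combine the results by the product argument of Ramsey theory. Namely, suppose that $\mathcal Z$ works for $\kappa$ colours and has set of rows $S$, and that $\mathcal Z'$ works for $\kappa^{|S|}$ colours. Then $\mathcal Z\times\mathcal Z'$ works for $\kappa$-colourings of pairs of rows. Add zero columns so that all the matrices have the same width $h$.

A matrix with column space $V(\theta_i)$ has rows $\theta_i^{-d_j}L_jX_i$, where $X_i$ is an $r\times h$ matrix of rank $r$. Hence each tuple $(X_0,\dots,X_e)$ gives a right invertible matrix over $R\otimes\Q$, and these matrices satisfy (c). Multiply all of them by one positive integer so that their entries lie in $R$. This gives (a) and preserves (c). The observation after Lemma \ref{deuber} gives (b).
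\end{proof}

\begin{prop}\label{positive}
For every partition of $[N]$ into finitely many internal sets, the indicator $g$ of one of the sets satisfies $J(g)>0$.
\end{prop}

\begin{proof}
Take $\mathcal X$ and $O$ from Lemma \ref{adelic}, with $\kappa$ the number of sets. The rows of the matrices $\tau^{-d}X$, for $0\leq d\leq D$ and $X\in\mathcal X$, generate a subgroup $\Lambda$ of $R^h$. It is finitely generated and torsion free, so it has a basis $b_1,\dots,b_e$.

We construct a random homomorphism $\psi:\Lambda\to\sZ$. Let $Q$ be an infinite factorial with $Q^3\leq N$. Choose $w\in NO\cap\sZ^h$ and $m_1,\dots,m_e\in[N/Q^2]$ uniformly and independently. Let $n_i$ be the least hyperinteger which is at least $b_{i,\infty}\cdot w$ and is congruent to $b_{i,f}\cdot w$ modulo $Q$. Put $\psi(b_i)=n_i+Qm_i$. For each $b\in\Lambda$,
\begin{equation}\label{psi}
\psi(b)=b_\infty\cdot w+O(N/Q),\qquad\psi(b)\equiv b_f\cdot w\pmod Q.
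\end{equation}
For $Y=\tau^{-d}X$, let $u_Y\in\sZ^r$ be obtained by applying $\psi$ to the rows of $Y$. Then $\pos(u_Y)=Y\pos(w)$.

\medskip
{\bfseries Claim:} Uniformly in $u$, the internal probability that $u_Y=u$ is $O(N^{-r})$.
\medskip

By \eqref{psi}, this event requires that $Y_\infty w=u+O(N/Q)$ and $Y_fw\equiv u\ (Q)$. Cover $NO$ by a grid of cubes of side $Q$. Since $Y_\infty$ has rank $r$ and $Q\leq N/Q$, the first requirement can be met only in a proportion $O(Q^{-r})$ of the cubes. By (a), the image of $Y_f$ modulo $Q$ has bounded index. So the second requirement holds for a proportion $O(Q^{-r})$ of the points of each cube.

Now fix $w$. The rows of $Y$ are linearly independent over $\Z$, so $u_Y$ is an affine function of $(m_1,\dots,m_e)$ of rank $r$. It takes a given value with probability $O((Q^2/N)^r)$. The product of the three bounds is $O(N^{-r})$, which proves the claim.

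By (b) and \eqref{psi}, the numbers $\psi(v_j(X))=L_j(u_{\tau^{-d_j}X})$ lie in $[N]$. So the partition colours the vectors $v_j(X)$. By (c), there are $X\in\mathcal X$ and the indicator $g$ of one of the sets such that, with positive Loeb probability,
\[
g^{[d]}(u_{\tau^{-d}X})=1\qquad\text{for all }d.
\]
The set of $u$ with $g^{[d]}(u)=1$ and $\overline{g^{[d]}}(\pos u)=0$ is null. By the claim, $u_{\tau^{-d}X}$ almost surely avoids it. Hence, with positive probability, the integrand of $J(g)$ is positive at $\xi=X\pos(w)=\pos(u_X)$. By the claim for $d=0$, the law of $\xi$ is absolutely continuous. Therefore $J(g)>0$.
\end{proof}

\subsection{Proof of the Main Theorem}

Fix a finite colouring of $\Q_{>0}$ and restrict it to $\N$. For each colour class $C$ form the functions $f_s$ of Section \ref{secdil}. The function $s\mapsto J(f_s)$ is measurable. Indeed, replace the local means by their averages over cubes of side $1/i!$ and classes modulo $i!$. The resulting integrals are measurable in $s$, and they tend to $J(f_s)$ by martingale convergence. By Proposition \ref{positive}, we can therefore choose $C$ so that
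\[
J_0=\int J(f_s)\,ds>0.
\]

Let $\epsilon>0$. Take $(F_s)$ and the thin set from Theorem \ref{dilation}. By Lemma \ref{primes}, take a $\tau$-sequence which avoids the thin set and satisfies $t_\infty/2\leq p_l/q_l\leq2t_\infty$. For a function $g$ on $[N_s]$ put
\[
S_l(g)=\st\ M_l^{-r}\sum_{u\in\sZ^r}\ \prod_{j=1}^k g\big(a_{l,d_j}L_j(u)\big),\qquad M_l=N_s/p_l^D.
\]
The function $T_{a_{l,d}}g$ lives on $[(p_l/q_l)^dM_l]$. So the sum is supported in $M_lB$ for a fixed standard cube $B$. By Lemma \ref{gvn} and Theorem \ref{dilation},
\[
\int|S_l(f_s)-S_l(F_s)|\,ds\leq K\sum_{d=0}^D\int\nil{T_{a_{l,d}}(f_s-F_s)}\,ds\leq K(D+1)\epsilon,
\]
where $K$ does not depend on $l$ or $\epsilon$.

Each $F_s^{[d]}$ is a truncated nilsequence. So Proposition \ref{indep} gives $S_l(F_s)\to J(F_s)$ for every $s$. By dominated convergence and \eqref{Jcont},
\[
\liminf_{l\to\infty}\int S_l(f_s)\,ds\geq J_0-O(\epsilon).
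\]
For small $\epsilon$ the right side is positive. Hence $S_l(f_s)>0$ for some standard $l$ and some $s$.

The hyperplanes $L_i=L_j$, for $i\neq j$, contain only $O(M_l^{r-1})$ points of $M_lB$. So there is $u$ outside all of them such that
\[
x_j=s\,a_{l,d_j}L_j(u)\in{}^*C\qquad(1\leq j\leq k).
\]
Let $t=p_l/q_l$, a standard rational. Then $x_j=sp_l^D\,t^{-d_j}L_j(u)$, so $x$ is a separated vector of ${}^*V(t)$. By transfer, $V(t)$ contains a separated vector with entries in $C$. This proves (iii) with separated solutions, and with it the Main Theorem.\qed

\subsection{Consequences}

\begin{cor}
There is an algorithm which decides whether a system \eqref{sys} is partition regular, and whether it is injectively partition regular.
\end{cor}

\begin{proof}
Compute the polynomial $P$ of Lemma \ref{poly}. If $P=0$, then (ii) holds. Otherwise, rescale $P$ and its variable (the latter by a positive factor) so that $P$ is monic with integer coefficients. Then (ii) says that $P$ has a positive real root and a root modulo every integer. The first property is decidable by Sturm's theorem, and the second by \cite{BB}. The additional condition for injectivity is checked by linear algebra.
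\end{proof}

The next result shows that the roots of an arbitrary polynomial can govern partition regularity. For $(T-1)^2$ its equations say that the numbers $x_hy^h$ form an arithmetic progression.

\begin{cor}\label{recurrence}
Let $q(T)=\sum_{i=0}^ea_iT^i\in\Z[T]$, with $e\geq1$ and $a_0a_e\neq0$, and let $H\geq2^e$. The system
\[
\sum_{i=0}^ea_i\,y^i\,x_{h+i}=0,\qquad0\leq h<H,
\]
is partition regular if and only if $q$ has a positive real root and a root in every $\Q_p$. In that case it is injectively partition regular.
\end{cor}

\begin{proof}
Multiply the $h$-th equation by $y^h$. The system takes the form \eqref{sys}, with the distinct monomials $y^j$. The space $V(t)$ consists of the solutions of $\sum_ia_it^iw_{h+i}=0$ for $0\leq h<H$. If $q(t)=0$, it contains $(1,\dots,1)$, so it is a Rado subspace.

Conversely, a Rado subspace contains a nonzero vector $w$ with entries $0$ and $1$. Consider the $H+1$ strings $(w_h,\dots,w_{h+e-1})$. None of them is zero, since the recurrence can be run in both directions. Two of them coincide, say for $h_1<h_2$. Then $\sigma=\sum_{h_1\leq h<h_2}w_{h+i}$ does not depend on $i\in\{0,\dots,e\}$, and it is positive. Summing the equations with $h_1\leq h<h_2$, we get $\sigma q(t)=0$, so $q(t)=0$. Now apply the Main Theorem.
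\end{proof}

The system \eqref{example} corresponds to $q=(T^3-19)(T^2+T+1)$, which has no rational root. The first factor has a positive real root, a root in $\Q_3$, and a root in $\Q_p$ for $p\equiv2\pmod3$. The second has a root in $\Q_p$ for $p\equiv1\pmod3$. This proves the assertions made about \eqref{example}.

An ultrafilter on $\N$ \emph{witnesses} a system if each of its members contains a solution.

\begin{cor}\label{family}
An arbitrary family of systems of the form \eqref{sys} has a common witness if and only if one sequence $(t_v)$ satisfies {\rm(ii)} for all of them.
\end{cor}

\begin{proof}
The witnesses of a system form a closed subset of $\beta\N$, which is nonempty exactly when the system is partition regular \cite{HS}. So a common witness exists if and only if every finite subfamily, written in disjoint variables, is a partition regular system. A block diagonal matrix satisfies the columns condition if and only if each diagonal block does. By the Main Theorem, the requirement is therefore that, for each $v$, the sets of admissible $t_v$ have the finite intersection property. By Lemma \ref{poly}, each of these sets is finite or imposes no restriction. Hence they have that property exactly when they have a common point.
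\end{proof}

Farhangi and Magner \cite[Conjecture 1]{FM} conjectured that a system
\[
a_ix_i+b_iy_i=c_iw_iz_i^n\qquad(1\leq i\leq m),
\]
with nonzero integer coefficients, is partition regular on $\Z\setminus\{0\}$ if and only if
\[
I=\bigcap_i\{a_i/c_i,\ b_i/c_i,\ (a_i+b_i)/c_i\}
\]
contains a rational $n$-th power. Suppose that all $a_i+b_i\neq0$. The Main Theorem shows that the system is partition regular on $\N$ if and only if $I$ contains a positive number and, for every $p$, an $n$-th power of $\Q_p$. For
\[
16x_1+17y_1=w_1z_1^8,\qquad16x_2+33y_2=w_2z_2^8
\]
we have $I=\{16,33\}$. The number $33\equiv1\pmod{32}$ is an eighth power in $\Q_2$. For odd $p$, the number $16$ is an eighth power in $\Q_p$, because one of $2,-2,-1$ is a square there. So this system is partition regular, and the conjecture is false.

\section{Further Studies}

Two features of \eqref{sys} are needed for the criterion.

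First, the variables $x_j$ must occur linearly. The coefficients of $x+y=w^2z^3$ satisfy the columns condition, but this equation is not partition regular \cite[Theorem 1]{FM}.

Second, the monomial must depend only on the column. If each entry of the matrix may have its own monomial, then equations $x_i=x_j$ allow us to encode an arbitrary polynomial system in $\mathbf y$, and both directions of the criterion fail. The system
\[
x_1=x_2=x_3,\qquad y_1x_1+y_2x_2=y_3x_3
\]
is partition regular by Schur's theorem, although its matrix is invertible when all the $y_i$ equal $t\neq0$. On the other hand, let $\sum_ia_iT^i=(T^3-19)(T^2+T+1)$. The system
\[
x_0=\dots=x_5,\qquad\sum_ia_iy^ix_i=0
\]
satisfies the analogue of (ii), but it has no solution in $\N$.

Our method leaves the following case open, since Proposition \ref{soft} and Theorem \ref{dilation} both use the multiplicativity of monomials.

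\medskip
{\bfseries Question:} For which polynomials $P_1,\dots,P_k\in\Z[y]$ and vectors $c_j\in\Q^m$ is the system $\sum_jc_jx_jP_j(y)=0$ partition regular?

\end{document}
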